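\documentclass[12pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools,mathrsfs,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\opm}{M}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ti}{{\rm t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
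\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\fl}{\mathscr{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\mat}[1]{\opm_{#1}(\C)}
\newcommand{\px}{\C\langle \boldsymbol{x}\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Values of nc polynomials and words]{Intersections of free loci and values of noncommutative polynomials and words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a noncommutative polynomial that is not composite. The main theorem of this article gives a constant $n_0$ such that a complex $n\times n$ matrix is a value of $f$ whenever its eigenspaces have dimension at most $n/n_0$, its trace is admissible, and its spectrum avoids the finitely many $\lambda$ for which $f-\lambda$ factors. The analogous statement holds, with no exceptional eigenvalues, for every nontrivial word map on $\PGL_n(\C)$. In particular, every such word map attains all regular elements once $n$ is large. The same method yields irreducibility of general fibers. These results are consequences of a local-global principle for cokernels of one-parameter families of linear pencils.
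\end{abstract}

\maketitle

\section{Introduction}

A basic question about a noncommutative polynomial $f$ is for which matrices $T$ the equation $f(X)=T$ has a solution; see \cite{KBMRY} for a survey. For multilinear $f$ the expected answer is the L'vov--Kaplansky conjecture, which Vitas \cite{Vit} recently proved for large matrices. Much less is known without linearity. Bre\v{s}ar and Vol\v{c}i\v{c} \cite{BV} showed that on large matrices every nonconstant $f$ has some value with distinct eigenvalues, and derived Waring-type theorems from this.

The parallel question for words in a free group has a longer history. By Borel's theorem \cite{Bor}, a nontrivial word map on a semisimple algebraic group is dominant. This gives no information about any particular element. For a general word it has not been known whether all regular semisimple elements of $\PGL_n(\C)$ are values, or whether a regular unipotent element is one; see the survey \cite{GKP}. The available results concern $n=2$ and special words \cite{BZ}, products of words in disjoint variables \cite{HLS}, or approximation in the rank metric \cite{ST}.

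We approach these equations through the free loci
$$\fl_n(f)=\{X\in\mat{n}^g\colon \det f(X)=0\}.$$
Helton, Klep and Vol\v{c}i\v{c} \cite{HKV,HKV2} proved that $f$ is irreducible exactly when $\det f$ is irreducible on $\mat{n}^g$ for large $n$. Applied to $f-\lambda$, their theorem describes the tuples at which $f$ has one prescribed eigenvalue. Solving $f(X)=T$ amounts to intersecting $n$ such hypersurfaces, with prescribed tangencies and ranks. They lie in an affine space and their number grows with the size of the matrices, so there is no formal reason for the intersection to be nonempty. We show that it is nonempty under mild conditions.

\subsection*{Main results}

Let $\px$ be the free algebra on $x_1,\dots,x_g$. A nonconstant $f\in\px$ is {\it composite} if $f=p(h)$ for some $h\in\px$ and a univariate polynomial $p$ of degree at least $2$. If $f$ is not composite, then
$$\Lambda(f)=\{\lambda\in\C\colon f-\lambda \text{ is a product of two nonconstant polynomials}\}$$
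is finite by the free Bertini theorem \cite[Theorem A]{Vol}.

\begin{thmA}\label{ta:poly}
Let $f\in\px$ be nonconstant and not composite. There exists $n_0\in\N$ such that $f(\mat{n}^g)$ contains every $T\in\mat{n}$ with the following properties:
\begin{enumerate}[\rm(i)]
\item every eigenspace of $T$ has dimension at most $n/n_0$;
\item no eigenvalue of $T$ lies in $\Lambda(f)$;
\item $\tr T=nf(0)$, in case $f-f(0)$ is a sum of commutators.
\end{enumerate}
\end{thmA}

Condition (iii) is necessary, and (i) holds for all cyclic matrices of size $n\ge n_0$. Some lower bound on $n$ is forced by polynomial identities. Composite polynomials have to be treated separately, since a nilpotent Jordan block is not a square; see Remark \ref{r:comp}. If $\Lambda(f)=\emptyset$, as is the case for all nonzero Lie polynomials, then the admissible matrices missed by $f$ have codimension at least $(n/n_0)^2-1$. For Lie polynomials, dominance was proved in \cite{BGKP} when $f$ is not an identity of $\mathfrak{sl}_2$.

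Let $F$ be the free group on $x_1,\dots,x_g$.

\begin{thmA}\label{ta:word}
For every $w\in F\setminus\{1\}$ there exists $n_0\in\N$ such that the image of $w$ on $\PGL_n(\C)$ contains the class of every $T\in\GL_n(\C)$ whose eigenspaces have dimension at most $n/n_0$. If $w\in[F,F]$ is not a proper power, then $w(\SL_n(\C)^g)$ contains every such $T\in\SL_n(\C)$.
\end{thmA}

Thus for $n\ge n_0$ every regular element of $\PGL_n(\C)$ is a value of $w$. By the Lefschetz principle, Theorems \ref{ta:poly} and \ref{ta:word} hold over every algebraically closed field of characteristic $0$. They leave open the matrices with a very large eigenspace, such as scalar matrices, and Theorem \ref{ta:poly} leaves open the eigenvalues in $\Lambda(f)$.

Next we extend the irreducibility theorem of \cite{HKV} from one eigenvalue to the whole matrix.

\begin{thmA}\label{ta:irr}
Let $f\in\px$ be nonconstant with $\Lambda(f)=\emptyset$, and let $w\in[F,F]\setminus\{1\}$ not be a proper power. For large $n$, the general fibers of $f\colon\mat{n}^g\to \overline{f(\mat{n}^g)}$ and $w\colon\GL_n(\C)^g\to\SL_n(\C)$ are irreducible.
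\end{thmA}

For products of two words in disjoint variables, irreducibility of general fibers is a theorem of Larsen, Shalev and Tiep \cite{LST}. The example $f=x_1^2x_2^2$, whose determinant is a square, shows that the assumption on $\Lambda(f)$ cannot be omitted.

Linearization turns $\lambda-f$ or $\lambda-w$ into a family $L$ of linear pencils parametrized by $\lambda\in\PP^1$. Its members are irreducible outside a finite set $\Sigma$. The three theorems above come from the study of such families, which we call {\it admissible curves} (Section \ref{s3}). The central result says that all obstructions are located at $\Sigma$.

\begin{thmA}\label{ta:pencil}
For every admissible curve $L$ there exist $m,n_0\in\N$ with the following property. Let $\cT$ be a torsion sheaf of length $n$ on $\PP^1$, supported outside $\Sigma$, whose stalks are generated by at most $n/n_0$ elements. Let $P$ be its characteristic form. Then $\cT\cong\coker L(X)$ for some tuple $X$ of $n\times n$ matrices if and only if $P\equiv\det L(X')$ modulo the divisor $m\Sigma$ for some tuple $X'$ of $n\times n$ matrices.
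\end{thmA}

The proof starts from a tuple lying on all the free loci of the family at once, and deforms it. To first order the deformation problem is linear, and is solved by Rosenbrock's theorem on pole placement \cite{Ros}. Linearizing at such a degenerate point is an idea from output feedback control \cite{Wan,RSW}, where it is applied to generic systems. Our systems are not generic: over $\Sigma$ the pencils degenerate, and the linearized problem is never solvable in full unless these pencils are themselves irreducible. The main new step is a choice of base point, with a long Jordan chain over $\Sigma$, that reduces this defect to a congruence for the determinant.

\section{Preliminaries}\label{s2}

In this section we collect facts on pencils and on maps of vector bundles over $\PP^1$. The phrase ``for large $n$'' means ``for all but finitely many $n$'', and ``general'' refers to a dense Zariski open set.

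\subsection{Linear pencils}\label{ss21}

We work with homogeneous pencils in $x_0,\dots,x_g$. A {\bf pencil} $V=\sum_iA_ix_i$ consists of finite-dimensional spaces $V_1,V_2$ and linear maps $A_0,\dots,A_g\colon V_1\to V_2$. A morphism of pencils is a pair of linear maps intertwining the coefficients. For $X\in\mat{n}^{g+1}$ let
$$V(X)=\sum_iA_i\otimes X_i\colon V_1^n\to V_2^n.$$
For $\xi=(\xi_{ib})\in(\C^n)^{g+1}$ and $y=(y_b)\in V_1^n$ write $\xi\cdot y=\sum_{i,b}\xi_{ib}A_iy_b$. We call the tuple $X[a]\in(\C^n)^{g+1}$ of $a$-th rows of the $X_i$ the {\bf $a$-th row} of $X$. The $a$-th component of $V(X)y$ is then $X[a]\cdot y$.

A pencil is {\bf semistable} if $\dim V_1=\dim V_2$ and $\dim\sum_iA_iU\ge\dim U$ for all subspaces $U\subseteq V_1$. It is {\bf stable} if in addition $V\ne0$ and the inequality is strict for $0\ne U\ne V_1$. We use the following facts.
\begin{enumerate}
\item $V$ is semistable if and only if $V(X)$ is invertible for some $X$. In that case $V(X)$ is invertible for general $X$ of every large size \cite{Kin,DM}.
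\item Semistable pencils form an abelian category of finite length whose simple objects are the stable pencils \cite{Kin}. In particular, endomorphisms of a stable pencil are scalar.
\item If $A_0=I$, then stability is irreducibility in the sense of \cite{HKV}. If moreover $V(I,X_1,\dots,X_g)$ is always invertible, then $A_1,\dots,A_g$ are jointly nilpotent \cite[Corollary 3.4]{KV}.
\end{enumerate}

\subsection{Three standard lemmas}

The first lemma is a special case of Rosenbrock's theorem \cite{Ros}. We write $\sO$ for the structure sheaf of $\PP^1$.

\begin{lem}\label{l:ros}
Let $\cT$ be a torsion sheaf of length $n=n_1+\dots+n_k$ on $\PP^1$ whose stalks are generated by $k$ elements. If $|n_i-n_j|\le1$ for all $i,j$, then $\cT$ is the cokernel of a map $\sO^k\to\bigoplus_j\sO(n_j)$.
\end{lem}

\begin{proof}
Choose a coordinate $z$ so that $\infty$ is outside the support. The Smith form of $\cT$ is a $k\times k$ polynomial matrix whose row degrees $\delta_j$ add up to the degree $n$ of its determinant. Suppose a matrix with this property has $\delta_1\ge\delta_2+2$. After constant column operations, the leading coefficients of its rows form the identity matrix. Add $z$ times the second column to the first. Then subtract a multiple of $z^{\delta_1-\delta_2-1}$ times the second row from the first row, so as to cancel $z^{\delta_1}$. The row degrees become $\delta_1-1,\delta_2+1,\delta_3,\dots,\delta_k$. Repeating this leads to the degrees $n_j$.
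\end{proof}

Next let $\Phi_0\colon\cE\to\cE'$ be a map of vector bundles on $\PP^1$ of constant rank, with kernel $\cK$ and cokernel $\cQ$. Let $\Sigma\subset\PP^1$ be finite and nonempty. Near $\Sigma$ fix a complement $\cE_0$ of $\cK$ in $\cE$ and a complement $\cQ_0$ of $\ran\Phi_0$ in $\cE'$. For $\Phi$ close to $\Phi_0$, the {\bf Schur complement} $\Phi^\sharp$ is the induced map
$$\cK\cong\cE/\cE_0\to\cE'/\Phi(\cE_0)\cong\cQ_0\cong\cQ,$$
defined near $\Sigma$.

\begin{lem}\label{l:red}
Assume $H^1(\cK\otimes\cK^*)=H^1(\cQ\otimes\cQ^*)=0$. There is a holomorphic map $\Phi\mapsto\Psi(\Phi)\in\Hom(\cK,\cQ)$, defined near $\Phi_0$, such that:
\begin{enumerate}
\item $\Psi(\Phi_0)=0$, and the derivative of $\Psi$ at $\Phi_0$ restricts a map to $\cK$ and projects it to $\cQ$;
\item locally on $\PP^1$, the maps $\Phi$ and $\Psi(\Phi)\oplus I$ differ by invertible left and right factors that are holomorphic in $\Phi$;
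\item near $\Sigma$ we have $\Psi(\Phi)=\alpha(\Phi)\Phi^\sharp\beta(\Phi)$ for holomorphic $\alpha,\beta$ with $\alpha(\Phi_0)=I$ and $\beta(\Phi_0)=I$.
\end{enumerate}
\end{lem}

\begin{proof}
Cover $\PP^1$ by a union $U_0$ of small discs around $\Sigma$ and the complement $U_1$ of smaller closed discs. Complements as above also exist near the closure of $U_1$. So we have Schur complements $\Phi^\sharp_0=\Phi^\sharp$ on $U_0$ and $\Phi^\sharp_1$ on $U_1$.

Over $U_j$ the complex $\Phi$ is a direct sum of $\Phi_j^\sharp$ and an isomorphism. Compose the inclusion of $\Phi_0^\sharp$ with the projection onto $\Phi_1^\sharp$. On $U_0\cap U_1$ this gives endomorphisms $\sigma$ of $\cK$ and $\tau$ of $\cQ$ with $\Phi_1^\sharp\sigma=\tau\Phi_0^\sharp$, both equal to $I$ at $\Phi_0$. Regluing $\cK$ and $\cQ$ by $\sigma$ and $\tau$ produces holomorphic families of bundles, between which the $\Phi_j^\sharp$ define a global map. These families are trivial near $\Phi_0$ by the assumption on $H^1$. Trivializing them gives $\Psi$. Part (1) follows because $\Phi_j^\sharp$ vanishes at $\Phi_0$.
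\end{proof}

\begin{lem}\label{l:fib}
Let $Y'\to Y\to B$ be morphisms of irreducible varieties, with $Y$ smooth. If $Y'\to B$ is dominant with irreducible general fiber, then so is $Y\to B$.
\end{lem}

\begin{proof}
Irreducibility of the general fiber means that $\C(B)$ is algebraically closed in the function field. The local ring of $Y$ at the generic point of the image of $Y'$ is normal and contains $\C(B)$. Hence it contains the algebraic closure of $\C(B)$ in $\C(Y)$, and the residue map embeds this field into $\C(Y')$.
\end{proof}

\section{Curves of pencils}\label{s3}

In this section we introduce admissible curves and the group that records their local obstructions.

Let $\cF,\cG$ be vector bundles of rank $d$ on $\PP^1$ such that $\cL=\det\cG\otimes\det\cF^*$ has degree $1$, and let $A_0,\dots,A_g\colon\cF\to\cG$ be bundle maps. The fiber of $L=\sum_iA_ix_i$ at $p\in\PP^1$ is a pencil $L_p$. A tuple $X\in\mat{n}^{g+1}$ gives a map $L(X)\colon\cF^n\to\cG^n$ and a section $\det L(X)\in H^0(\cL^n)$. Here $\cL^n$ is a tensor power, while $\cF^n,\cG^n$ are direct sums.

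Let $\Sigma\subset\PP^1$ be finite and nonempty. We say that $L$ is an {\bf admissible curve} with exceptional set $\Sigma$ if
\begin{enumerate}[({A}1)]
\item every $L_p$ is semistable, and $L_p$ is stable for $p\notin\Sigma$;
\item $L_p\not\cong L_q$ whenever $p\notin\Sigma$ and $q\neq p$;
\item for $p\notin\Sigma$, the extension $L/\fm_p^2L$ of $L_p$ by itself does not split.
\end{enumerate}
We fix such an $L$ until the end of Section \ref{s5}. The composition factors of the $L_q$ for $q\in\Sigma$ are the {\bf exceptional pencils}. There are finitely many, and by (A2) no $L_p$ with $p\notin\Sigma$ is among them. A tuple $X$ is {\bf regular} if $L_q(X)$ is invertible for all $q\in\Sigma$. The {\bf characteristic form} of a torsion sheaf $\cT$ of length $n$ is the section of $\cL^n$, unique up to a scalar, whose order at each point is the length of $\cT$ there.

Let $\cO$ be the ring of rational functions without poles in $\Sigma$. Let $\pi\in\cO$ have a simple zero at every point of $\Sigma$, and put $\cO_r=\cO/\pi^r\cO$. We trivialize $\cF$, $\cG$ and $\sO(1)$ near $\Sigma$, so that $A_i\in\opm_d(\cO)$ and $\det L(X)\in\cO$.

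\subsection{Pencils of sections}

Let $\Gamma(e)$ be the pencil formed by the maps $A_i\colon H^0(\cF(e))\to H^0(\cG(e))$.

\begin{lem}\label{l:hom}
There exist $e_0,r_0\in\N$ such that for $e\ge e_0$:
\begin{enumerate}
\item for $p\notin\Sigma$, the space $\Hom(\Gamma(e),L_p)$ is spanned by the evaluation at $p$;
\item every morphism from $\Gamma(e)$ to an exceptional pencil annihilates the sections divisible by $\pi^{r_0}$.
\end{enumerate}
\end{lem}

\begin{proof}
For a pencil $S=\sum_iC_ix_i$ consider the bundle map
$$\theta\colon(\cF\otimes S_2^*)^{g+1}\to(\cF\otimes S_1^*)\oplus(\cG\otimes S_2^*),\qquad
(y_i)\mapsto\Big(-\sum_i(1\otimes C_i^\ti)y_i,\ \sum_i(A_i\otimes1)y_i\Big).$$
By the definition of a morphism, $\Hom(\Gamma(e),S)$ is dual to $\coker H^0(\theta(e))$. Likewise $\Hom(L/\fm_q^jL,S)$ is dual to $\coker\theta\otimes\sO/\fm_q^j$. If $H^1(\ker\theta(e))=0$, then $\coker H^0(\theta(e))$ embeds into $H^0(\coker\theta(e))$.

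Let $S=L_p$ with $p\notin\Sigma$. By (A1) and (A2), $\coker\theta$ is supported at $p$, and by (A3) it has length $1$. As $p$ varies, $\ker\theta$ is a subsheaf of fixed rank and degree in a fixed bundle. So it has only finitely many splitting types, and $H^1(\ker\theta(e))=0$ for large $e$ uniformly in $p$. This proves (1).

If $S$ is exceptional, then $\coker\theta$ is supported in $\Sigma$. It is therefore annihilated by a power of $\pi$, which proves (2).
\end{proof}

\subsection{The local algebra}

For a subalgebra $\cB\subseteq\opm_d(\cO)$ write $\cB_r$ for its image in $\opm_d(\cO_r)$. If $A_i\in\cB$, then left multiplication by the $A_i$ makes $\cB_r$ a pencil with both spaces equal to $\cB_r$. The direct sum $\cB_r^\nu$ consists of $d\times d\nu$ matrices. Its {\bf generators} are the $\nu$ block rows of the identity matrix of size $d\nu$.

\begin{lem}\label{l:alg}
For a suitable trivialization of $\cG$ there exist $m\ge2$ and a unital subalgebra $\cB\subseteq\opm_d(\cO)$ such that:
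\begin{enumerate}
\item $\pi^m\opm_d(\cO)\subseteq\cB$, $A_i\in\cB$ and $\sum_iA_i\cB=\cB$;
\item for $r\ge m$ and $\nu\ge1$, the pencil $\cB_r^\nu$ is semistable with exceptional composition factors, and no proper semistable subpencil contains its generators.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a regular tuple $Z$, of size $s$ say. Let $R_{ab}\in\opm_d(\cO)$ be the blocks of $L(Z)^{-1}$, and let $\cA$ be the unital $\C$-algebra generated by all $R_{ab}A_i$.

Let $p$ be general. If $U\subseteq\C^d$ is invariant under $\cA(p)$, then $L_p(Z)^{-1}$ maps $(\sum_iA_i(p)U)^s$ into $U^s$. Hence $U$ is trivial by stability, and $\cA(p)=\mat{d}$ by Burnside's theorem.

Let $\cC\subseteq\cO$ be the algebra generated by the traces of elements of $\cA$. We claim that its fraction field is $\C(\PP^1)$. Otherwise there are distinct general points $p,q$ that $\cC$ does not separate. The irreducible representations of $\cA$ at $p$ and $q$ are then intertwined by some $\varphi\in\GL_d(\C)$. If $\sum_iA_i(p)y_i=0$, then $R_{ab}(q)\sum_iA_i(q)\varphi y_i=0$ for all $a,b$, so $\sum_iA_i(q)\varphi y_i=0$. Thus $\varphi$ extends to an isomorphism $L_p\to L_q$, contrary to (A2).

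The values on $\cA$ of the Capelli polynomial with $d^2$ alternating variables span a nonzero ideal of $\cA$. By Razmyslov's trace identity this ideal is a $\cC$-module; see \cite[Section 1.4]{Row}. It spans the simple algebra $\opm_d(\C(\PP^1))$ over the fraction field of $\cC$, so it contains $\tau\opm_d(\cC)$ for some nonzero $\tau\in\cC$. Choose a finitely generated subalgebra of $\cC$ with the same fraction field. It contains a nonzero ideal of its normalization, and this normalization is the coordinate ring of an affine neighborhood of $\Sigma$. It follows that there is $m\ge2$ such that the algebra $\cB=\cA+\pi^m\opm_d(\cO)$ satisfies $\cB_r=\cA_r$ for all $r\ge m$.

The right $\cB$-module $\cB'=\sum_iA_i\cB$ contains $\pi^m\opm_d(\cO)$, and $L(Z)$ maps $\cB^s$ bijectively onto $(\cB')^s$. The Krull--Schmidt theorem, applied modulo $\pi^m$, gives $\cB'=\gamma\cB+\pi^m\opm_d(\cO)$ for some $\gamma\in\cB'$. Since the ranges of the $A_i(q)$ span $\C^d$ for $q\in\Sigma$, we have $\gamma\in\GL_d(\cO)$ and $\cB'=\gamma\cB$. Changing the trivialization replaces $A_i$ by $\gamma^{-1}A_i$ and leaves $\cA$ unchanged. This gives (1).

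The pencil $\cB_r^\nu$ is semistable because it is invertible at $Z$. It is a subpencil of $(L/\pi^rL)^{d\nu}$, so its composition factors are exceptional. A semistable subpencil is again invertible at $Z$, so its first space is invariant under $\cA$. Now (2) follows from $\cA_r=\cB_r$.
\end{proof}

Fix $m$ and $\cB$ as in Lemma \ref{l:alg}. For $r\ge m$ let
$$G_r=\det(\cB_r^\times)\subseteq\cO_r^\times,\qquad G=G_m.$$
These are connected closed subgroups containing $\C^*$, and $G_r$ is the preimage of $G$. An invertible matrix over the finite-dimensional algebra $\cB_r$ can be reduced by elementary operations to the form $\diag(b,1,\dots,1)$. Hence
\begin{equation}\label{e:det}
\det L(X)\in G_r\pmod{\pi^r}\qquad\text{for every regular }X.
\end{equation}
Theorem \ref{ta:pencil} is therefore a consequence of the next statement, which is proved in Section \ref{s5}.

\begin{thm}\label{t:main}
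There exists $n_0\in\N$ such that the following holds for all $k\ge1$ and $n\ge kn_0$. Let $\cT$ be a torsion sheaf of length $n$, supported outside $\Sigma$, whose stalks are generated by $k$ elements. If its characteristic form lies in $G$ modulo $\pi^m$, then $\cT\cong\coker L(X)$ for some $X\in\mat{n}^{g+1}$.
\end{thm}

\section{Common points of the free loci}\label{s4}

Here we construct tuples $X$ at which every $L_p$ is singular. Their corank is exactly one outside $\Sigma$, and their structure over $\Sigma$ is prescribed.

Fix $\nu\ge1$ and $r\ge m$. Choose $e$ so large that $e'=e-r|\Sigma|$ is at least $e_0$, that $\sum_iA_iH^0(\cF(e'))=H^0(\cG(e'))$, and that
\begin{equation}\label{e:van}
H^1\big(\cF(e)(-(2r+r_0)\Sigma)\big)=H^1\big(\cG(e)(-(2r+r_0)\Sigma)\big)=0.
\end{equation}
In particular, global sections of $\cF(e)$ and $\cG(e)$ can be prescribed modulo $\pi^{2r+r_0}$. Let $V\subseteq\Gamma(e)\oplus\cB_r^\nu$ be the subpencil of pairs $(v,W)$ such that $v$ is congruent modulo $\pi^r$ to the first column of $W$. There is an exact sequence
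$$0\to\Gamma(e')\to V\to\cB_r^\nu\to0,$$
and consequently $V_2=\sum_iA_iV_1$.

Let $r'=r+r_0$, and let $V'\subseteq\Gamma(e')$ consist of the sections that are divisible by $\pi^{r'}$ as elements of $\Gamma(e)$. Sending $W$ to the pair formed by its first column and its reduction modulo $\pi^r$ defines a surjection $\cB_{r'}^\nu\to V/V'$. Let $u_1,\dots,u_\nu\in V_1$ lift the images of the generators.

\begin{lem}\label{l:V}
For $p\notin\Sigma$, the space $\Hom(V,L_p)$ is spanned by $(v,W)\mapsto v(p)$. A morphism from $V$ to an exceptional pencil that annihilates $u_1,\dots,u_\nu$ is zero.
\end{lem}

\begin{proof}
By Lemma \ref{l:alg}(2) we have $\Hom(\cB_r^\nu,L_p)=0$. So the first claim follows from Lemma \ref{l:hom}(1) applied to $\Gamma(e')$. A morphism as in the second claim annihilates $V'$ by Lemma \ref{l:hom}(2). It thus induces a morphism on $\cB_{r'}^\nu$ whose kernel is semistable and contains the generators. This kernel is everything by Lemma \ref{l:alg}(2).
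\end{proof}

For $n\ge\nu+\dim V_1$ choose $u_{\nu+1},\dots,u_n$ spanning $V_1$, and write $u=(u_b)_b=(v,W)$. Then $v$ is a section of $\cF(e)^n$, and $W$ is a $dn\times d\nu$ matrix over $\cO_r$ whose top square block is $I$. The map
\begin{equation}\label{e:onto}
(\C^n)^{g+1}\to V_2,\qquad\xi\mapsto\xi\cdot u,
\end{equation}
is surjective; let $K$ be its kernel. We call the indices $1,\dots,\nu$ {\bf distinguished}. Let $X'$ denote the tuple obtained from $X$ by deleting the distinguished rows and columns.

\begin{prop}\label{p:base}
Let $n$ be large, and let the rows $X[a]$ with $a>\nu$ be general elements of $K$. Then $X'$ is regular.

Furthermore, let $B\in\opm_\nu(\cB_r)$ be any matrix whose first column over $\cO_r$ is zero, with block rows $B_1,\dots,B_\nu$. If the distinguished rows of $X$ are general subject to $X[a]\cdot u=(0,B_a)$, then
$$L(X)v=0,\qquad L(X)W\equiv\begin{pmatrix}B\\0\end{pmatrix}\pmod{\pi^r},\qquad \ker L_p(X)=\C v(p)\neq0\quad\text{for all }p\notin\Sigma.$$
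\end{prop}

\begin{proof}
Let $S=\sum_iC_ix_i$ be an exceptional pencil, or $S=L_p$ for some $p\notin\Sigma$. Put $s=\dim S_1\le d$. For $y\in S_1^n$ let $\rho(y)$ be the rank of the map $K\to S_2$, $\xi\mapsto\xi\cdot y$. We study the solutions $y$ of
\begin{equation}\label{e:low}
X[a]\cdot y=0\qquad\text{for all }a>\nu.
\end{equation}
For fixed $y$, these equations have codimension $(n-\nu)\rho(y)$ in $K^{n-\nu}$.

If $\rho(y)=0$, then $\xi\cdot u\mapsto\xi\cdot y$ is well defined on $V_2$. Since the $C_i$ have no common kernel, $u_b\mapsto y_b$ is well defined on $V_1$. So in this case $y$ is the image of $u$ under a morphism $V\to S$.

In general let $H\subseteq\C^n$ be the space of linear relations among the $u_b$. Let $U=\{\sum_b\eta_by_b\colon\eta\in H\}\subseteq S_1$ and $j=\dim U$. Because $H^{g+1}\subseteq K$, we have $\rho(y)\ge\dim\sum_iC_iU$. By stability, $0<\rho(y)<s$ implies $\rho(y)>j$. The pairs $(S,y)$ with a given $j$ depend on at most $jn+d\dim V_1+d^2+1$ parameters, which is less than $(n-\nu)(j+1)$ for large $n$. Hence for general rows, every solution of \eqref{e:low} for every $S$ has $\rho(y)\in\{0,s\}$.

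Let $S$ be exceptional. A vector in $\ker S(X')$ is a solution of \eqref{e:low} with $y_1=\dots=y_\nu=0$. If $\rho(y)=0$, then $y=0$ by Lemma \ref{l:V}. The vectors with $\rho(y)=s$ depend on $s(n-\nu)$ parameters, and each imposes $s(n-\nu)$ conditions on the rows. So the incidence variety has dimension at most $\dim K^{n-\nu}$. Its nonempty fibers over $K^{n-\nu}$ are invariant under scaling of $y$, and therefore it does not dominate $K^{n-\nu}$. Thus $S(X')$ is invertible for all exceptional $S$, which means that $X'$ is regular.

Now let $S=L_p$. The pairs $(p,y)$ with $\rho(y)=d$ depend on $dn+1$ parameters. For general rows, those that satisfy \eqref{e:low} therefore form a set of dimension at most $d\nu+1$. The distinguished rows range over a translate of $K^\nu$, on which each such pair imposes $d\nu$ conditions. The resulting incidence variety has dimension at most $\dim K^\nu+1$. Together with $(p,y)$, a fiber contains $(p,\alpha y+\beta v(p))$ for all $\alpha\ne0$ and $\beta$. Here $v(p)\ne0$ because the $u_b$ span $V_1$, and $\rho(v(p))=0$. So the nonempty fibers have dimension at least $2$, and the general fiber is empty. Every $y\in\ker L_p(X)$ then has $\rho(y)=0$, and $y\in\C v(p)$ by Lemma \ref{l:V}. The two remaining identities hold by the choice of the rows.
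\end{proof}

\section{Deformation to a prescribed cokernel}\label{s5}

In this section we prove Theorem \ref{t:main} and a companion irreducibility result. Set
$$\mu=\dim\cO_m,\qquad\ell=4\mu+2,\qquad D=d\ell,\qquad R=mD.$$
We apply Section \ref{s4} with $\nu=\ell+1$ and $r=2R$. Let $n_0>R|\Sigma|$ be such that Proposition \ref{p:base} holds for all sizes at least $n_0$. None of these constants depends on $k$.

\begin{lem}\label{l:conj}
For every $k$ there are diagonal matrices $\delta_1,\dots,\delta_\ell\in\GL_k(\cO)$ such that the map
$$\SL_k(\C)^\ell\to\SL_k(\cO_m),\qquad(\eta_1,\dots,\eta_\ell)\mapsto(\delta_\ell\eta_\ell^d\delta_\ell^{-1})\cdots(\delta_1\eta_1^d\delta_1^{-1}),$$
attains every value at a point where it is a submersion.
\end{lem}

\begin{proof}
Choose $\delta_1,\dots,\delta_\mu$ general modulo $\pi^m$. Then for $i\ne j$ the $\mu$ ratios $(\delta_s)_{ii}/(\delta_s)_{jj}$ form a basis of $\cO_m$. Hence $\sum_s\delta_s\mathfrak{sl}_k(\C)\delta_s^{-1}$ contains the space $\mathfrak{o}$ of matrices over $\cO_m$ with zero diagonal.

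Consider the analogous product of $2\mu+1$ factors for the sequence $\delta_1,\dots,\delta_\mu,I,\delta_1,\dots,\delta_\mu$. Take the point where the middle argument is a general $\eta$ and the others are $I$. There the range of the differential contains a translate of $\mathfrak{o}+\eta^d\mathfrak{o}\eta^{-d}=\mathfrak{sl}_k(\cO_m)$. So the values at submersive points contain a dense open subset of the connected group $\SL_k(\cO_m)$. Every element is a product of two members of this subset, so it suffices to repeat the sequence.
\end{proof}

\subsection{The parameter space}\label{ss51}

Let $n\ge kn_0$ and write $n=n_1+\dots+n_k$ with $|n_i-n_j|\le1$. Choose $u^{(j)}=(v^{(j)},W^{(j)})$ of size $n_j$ as in Section \ref{s4}, and set $v=\bigoplus_jv^{(j)}$ and $W=\bigoplus_jW^{(j)}$. There are now $k\nu$ distinguished indices, and $X'$ is obtained by deleting all of them. By \eqref{e:onto}, a row of $X\in\mat{n}^{g+1}$ can be chosen so that its products with $u^{(1)},\dots,u^{(k)}$ are arbitrary elements of $V_2$.

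The first $\ell$ distinguished indices of each summand carry $D$ coordinates of $\cO^{dn}$. We call them {\bf chain coordinates}, and arrange them into $D$ blocks of size $k$, where block $\alpha$ contains the $\alpha$-th coordinate of every summand. With respect to these blocks let
$$H=\diag(h_1,\dots,h_D),\qquad N=\begin{pmatrix}0&\gamma_1&&\\&0&\ddots&\\&&\ddots&\gamma_{D-1}\\&&&0\end{pmatrix}.$$
The blocks $\gamma_\alpha$ are fixed diagonal matrices: $\gamma_{sd}=\delta_s^{-1}\delta_{s+1}$, and $\gamma_\alpha=I$ if $d\nmid\alpha$. The blocks $h_\alpha$ depend on a parameter $\eta=(\zeta,\eta_0,\dots,\eta_\ell)$. Here $\zeta\in\C^*$, $\eta_1,\dots,\eta_\ell\in\SL_k(\C)$, and $\eta_0\in\SL_k(\cO_r)$ is congruent to $I$ modulo $\pi^m$. We set $h_\alpha=\zeta\eta_s$ for $(s-1)d<\alpha\le sd$, except that $h_1=\zeta\eta_1\eta_0$. Then $\det H\in\C^*$, and
\begin{equation}\label{e:h}
h(\eta):=h_D\gamma_{D-1}^{-1}h_{D-1}\cdots\gamma_1^{-1}h_1
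=\zeta^D\delta_\ell^{-1}(\delta_\ell\eta_\ell^d\delta_\ell^{-1})\cdots(\delta_1\eta_1^d\delta_1^{-1})\delta_1\eta_0.
\end{equation}
By Lemma \ref{l:conj}, $\eta\mapsto h(\eta)$ maps onto a coset of $\C^*\SL_k(\cO_R)$, with a submersive point in every fiber.

Let $t\in\C$ and $\ve\in\opm_k(\cO_r)$. Let $b=\diag(b_1,\dots,b_k)$ with $b_j\in\cB_r^\times$, acting on the last distinguished index of each summand. Define
\begin{equation}\label{e:B}
B=\big(tH+\pi^mN+\pi^mE_{D1}\otimes\ve\big)\oplus b,
\end{equation}
where $E_{D1}\otimes\ve$ has $\ve$ in the lower left block and zeros elsewhere. Modulo $\pi^m$, the $d\times d$ blocks of the first summand that belong to pairs of distinguished indices are scalar. Hence $B\in\opm_{k\nu}(\cB_r)$. Let $\cY$ be the variety of all $y=(t,\eta,b,\ve,X)$ such that
\begin{equation}\label{e:Y}
L(X)W\equiv\begin{pmatrix}B\\0\end{pmatrix}\pmod{\pi^r},
\end{equation}
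with the distinguished indices listed first. It is an affine bundle over the space of $(t,\eta,b,\ve)$, and is therefore smooth.

For $t=0$ and $\ve=0$, the matrix $B$ is independent of $\eta$. It is then a direct sum of $k$ matrices with zero first column. Applying Proposition \ref{p:base} to each of them gives a tuple $X^0=\bigoplus_jX^{(j)}$. We call the resulting points $y_0=(0,\eta,b,0,X^0)\in\cY$ {\bf base points}. The regular tuple $(X^0)'$ can be chosen first, and after that $b$ and $\eta$ are arbitrary.

\subsection{Reduction to $k\times k$ matrices}

Lift $W$ to a matrix over $\cO$ whose first block of chain columns equals $v$. Complete it by the non-distinguished standard basis vectors to a matrix $\hat W\in\GL_{dn}(\cO)$; note that $\det\hat W\equiv1\pmod{\pi^r}$. Let $\Theta$ be the diagonal matrix that equals $\pi^{m(\alpha-1)}$ on the $\alpha$-th block of chain coordinates and $1$ elsewhere. Let $\cE\supseteq\cF^n$ and $\cE'\supseteq\cG^n$ be the vector bundles that agree with $\cF^n$ and $\cG^n$ outside $\Sigma$, and whose bases near $\Sigma$ are the columns of $\hat W\Theta^{-1}$ and $\Theta^{-1}$, respectively.

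For $y\in\cY$, the matrix of $L(X)$ in these bases is $\Theta L(X)\hat W\Theta^{-1}$. Conjugation by $\Theta$ divides the superdiagonal in \eqref{e:B} by $\pi^m$ and turns the corner $\pi^m\ve$ into $\pi^R\ve$. The error terms in \eqref{e:Y} remain divisible by $\pi^{r-R}=\pi^R$. Hence $L(X)$ extends to a bundle map $\Phi\colon\cE\to\cE'$ with the same determinant, and
\begin{equation}\label{e:Phi}
\Phi\equiv\begin{pmatrix}tH+N&0&\star\\0&b&\star\\0&0&L(X')\end{pmatrix}\pmod{\pi^R}.
\end{equation}
In particular,
\begin{equation}\label{e:detY}
\det L(X)\equiv t^{Dk}\det H\cdot\det b\cdot\det L(X')\pmod{\pi^R}.
\end{equation}

Let $\Phi_0$ correspond to a base point $y_0$. It has corank $k$ everywhere: outside $\Sigma$ by Proposition \ref{p:base}, and on $\Sigma$ by \eqref{e:Phi}. Its kernel is $\cK=\sO(-e)^k$, embedded by $v$. Since $\Phi_0$ is a direct sum of $k$ maps of corank one, a comparison of degrees gives
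$$\cQ=\coker\Phi_0\cong\bigoplus_j\sO(n_j-e).$$
Near $\Sigma$, the first block of chain coordinates is a basis of $\cK$, and the last block gives a basis of $\cQ$. We use the remaining basis vectors of $\cE$ as $\cE_0$, and the last block in $\cE'$ as $\cQ_0$. Because $|n_i-n_j|\le1$, Lemma \ref{l:red} applies. It yields a holomorphic map $y\mapsto\Psi(y)\in\Hom(\cK,\cQ)$ on a neighborhood of $y_0$ in $\cY$, and $\Psi(y)$ depends only on $X$.

Eliminating the superdiagonal in \eqref{e:Phi} gives $\Phi^\sharp\equiv(-1)^{D-1}t^Dh(\eta)\pmod{\pi^R}$. Therefore
\begin{equation}\label{e:U}
\Psi(y)\equiv t^DU(y)\pmod{\pi^R},\qquad U(y):=(-1)^{D-1}\alpha(\Phi)h(\eta)\beta(\Phi)\in\GL_k(\cO_R).
\end{equation}
Identify $\det\cQ\otimes\det\cK^*$ with $\cL^n$. Lemma \ref{l:red}(2) and \eqref{e:detY} show that $\det\Psi(y)$ and $\det L(X)$ are nonzero sections with the same zeros when $t\neq0$, and that their ratio extends to a nonvanishing holomorphic function $c(y)$ near $y_0$. Consequently
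\begin{equation}\label{e:detU}
\det U(y)=c(y)\det H\cdot\det b\cdot\det L(X')\quad\text{in }\cO_R.
\end{equation}
By \eqref{e:det}, $U$ takes values in the manifold $\cU=\{U\in\GL_k(\cO_R)\colon\det U\in G_R\}$.

Since $n_j\ge R|\Sigma|$, reduction of $\Hom(\cK,\cQ)$ modulo $\pi^R$ has a linear right inverse $\sigma$. Put
$$Q(y)=\Psi(y)-t^D\sigma(U(y))\in\Hom(\cK,\cQ(-R\Sigma)).$$

\begin{prop}\label{p:sub}
Let $y_0$ be a base point whose parameter $\eta$ is a submersive point of $h$. Then
$$(t,U,Q)\colon\cY\to\C\times\cU\times\Hom(\cK,\cQ(-R\Sigma))$$
is a submersion at $y_0$.
\end{prop}

\begin{proof}
The function $t$ is a submersion, so it suffices to consider $(U,Q)$ on $\{t=0\}$, where $Q=\Psi$. We use three kinds of variations.

First vary $\eta$ and keep $X=X^0$. Then $Q=0$ and $U=(-1)^{D-1}h(\eta)$. This produces all directions tangent to the coset of $\C^*\SL_k(\cO_R)$ through $U(y_0)$.

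Second, vary $b$. Adjust only the distinguished rows of $X$, so that \eqref{e:Y} and $L(X)v=0$ remain valid. Then $\Phi$ has corank $k$ everywhere, so $Q=0$. Since $X'$ is unchanged, \eqref{e:detU} shows that $\det U$ moves in all directions of $G_R/\C^*$. The first two variations thus produce all tangent directions of $\cU$ while $Q$ stays $0$.

Third, vary $\ve$ and $X$. Let $\omega\in\Hom(\cK,\cG^n)$ and $\ve\in\opm_k(\cO)$. Suppose that, modulo $\pi^r$, the map $\omega$ equals $\pi^m\ve$ in the last block of chain coordinates and $0$ elsewhere. By \eqref{e:onto} there is a tangent vector to $\cY$ with components $\ve$ and $\dot X$ such that $L(\dot X)v=\omega$. By Lemma \ref{l:red}(1), the derivative of $Q$ along it is the image $\bar\omega$ of $\omega$ in $\Hom(\cK,\cQ)$. It remains to show that every map $\cK\to\cQ(-R\Sigma)$ is such an $\bar\omega$.

By \eqref{e:van} we may require the congruences for $\omega$ modulo $\pi^{r+R}$. Then $\bar\omega\equiv\pi^R\ve\pmod{\pi^{r+R}}$ in the chosen basis of $\cQ$, and $\ve$ is arbitrary. So it is enough to obtain the maps $\cK\to\cQ(-(r+R)\Sigma)$. The sheaf $\ran\Phi_0$ is a quotient of $\cE$, which contains $\cF^n$ with finite colength. Thus \eqref{e:van} implies
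$$H^1\big(\ran\Phi_0\otimes\sO(e)(-(r+R)\Sigma)\big)=0,$$
and each of these maps lifts to $\omega\colon\cK\to\cE'(-(r+R)\Sigma)$. The latter sheaf is contained in $\cG^n(-r\Sigma)$. Hence $\omega$ is of the required kind, with $\ve=0$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

Let $P$ be the characteristic form of $\cT$. Modulo $\pi^R$, both $P$ and $\det L((X^0)')$ lie in $G_R$. So we can choose $b$ with
$$\det b\cdot\det L((X^0)')\equiv P\pmod{\pi^R},$$
and then complete the choice of $X^0$.

By Lemma \ref{l:ros} there is $\Psi^*\in\Hom(\cK,\cQ)$ with cokernel $\cT$. Let $U^*$ be its reduction modulo $\pi^R$. Its determinant is a scalar multiple of $P$. By \eqref{e:detU} the same is true of $\det U(y_0)$, for every $\eta$. By \eqref{e:h} we can therefore choose a submersive point $\eta$ of $h$ with $U(y_0)=U^*$.

The curve
$$t\mapsto\big(t,\ U^*,\ t^D(\Psi^*-\sigma(U^*))\big)$$
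starts at the image of $y_0$. By Proposition \ref{p:sub} it lifts to a curve $y(t)$ in $\cY$ for small $t$, and then $\Psi(y(t))=t^D\Psi^*$. For $t\ne0$, Lemma \ref{l:red}(2) gives $\coker\Phi\cong\cT$. The maps $\Phi$ and $L(X)$ agree outside $\Sigma$, and their common determinant does not vanish on $\Sigma$. Thus $\coker L(X)\cong\cT$.\qed

\subsection{Irreducible fibers}

Let $\hat\cP_n$ be the variety of $P\in H^0(\cL^n)$ that lie in $G$ modulo $\pi^m$, and let $\cP_n=\hat\cP_n/\C^*$.

\begin{thm}\label{t:irr}
Assume that $G/\C^*$ is unipotent. For $n\ge n_0$, the map $X\mapsto[\det L(X)]$ from regular tuples to $\cP_n$ has irreducible general fiber.
\end{thm}

\begin{proof}
Take $k=1$. Dividing $\Psi$, $U$ and $Q$ by $c(y)$, we may assume
$$\Psi=\det L(X),\qquad U=\det H\cdot\det b\cdot\det L(X').$$
Now $U$ and $Q$ are regular functions on $\cY$. The three variations in Proposition \ref{p:sub} still show that $(t,U,Q)$ is a submersion at every base point.

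Fix general non-distinguished rows, and let $\cY_0$ be the set of base points with these rows that satisfy the conclusions of Proposition \ref{p:base}. It is an open subset of an affine bundle over the space of $(\eta,b)$, and it meets every fiber. Write $\bar P$ for $P$ modulo $\pi^R$, and consider
$$Y=\big\{(y,P)\in\cY\times\hat\cP_n\colon U(y)=\bar P,\ Q(y)=t^D(P-\sigma(\bar P))\big\},\qquad Y'=Y\cap(\cY_0\times\hat\cP_n).$$
Along $Y'$ the map $(t,P)\colon Y\to\C\times\hat\cP_n$ is smooth, by base change. The variety $Y'$ is an affine bundle over $\cY_0$, so it is irreducible. Hence it lies in one component $Y''$ of the smooth locus of $Y$, and $t$ is not identically zero on $Y''$.

The fiber of $Y'$ over $[P]\in\cP_n$ is isomorphic to $\{y\in\cY_0\colon U(y)\in\C^*\bar P\}$. This condition restricts $b$ to a coset of the kernel of $\det\colon\cB_r^\times\to G_R/\C^*$. The kernel is connected because $G_R/\C^*$ is unipotent, and hence simply connected. So the fibers of $Y'\to\cP_n$ are nonempty and irreducible. By Lemma \ref{l:fib}, $Y''\to\cP_n$ has irreducible general fiber. On $Y''$ we have $\det L(X)=t^DP$, so $(y,P)\mapsto X$ maps $Y''\cap\{t\ne0\}$ to regular tuples compatibly with the maps to $\cP_n$. A second application of Lemma \ref{l:fib} finishes the proof.
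\end{proof}

\section{Polynomials and words}\label{s6}

We now attach admissible curves to polynomials and words and determine their groups $G$. Both tasks depend on a classification of certain trace identities.

\subsection{Trace identities}

Let $\varphi$ be a nonconstant polynomial or a nontrivial word, and let $\varphi'(X)E$ denote its derivative at $X$ in the direction $E$. We say that $\psi\in\C(z)$ is {\bf null} for $\varphi$ if
$$\tr\big(\psi(\varphi(X))\cdot\varphi'(X)E\big)=0$$
for all $E$ and all general $X$ of large size. The null functions form a vector space.

The next proof passes to symbols of differential operators, a device used for noncommutative equations by Makar-Limanov \cite{ML}. It then applies the classical criterion for a null Lagrangian \cite[Theorem 4.7]{Olv}.

\begin{lem}\label{l:null}
Let $h\in\px$ be homogeneous and nonconstant. If $z^\kappa$ is null for $h$, where $\kappa\in\mathbb{Z}$, then $\kappa=0$.
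\end{lem}

\begin{proof}
Write $h'(X)E=\sum_i\sum_sa_{is}(X)E_ib_{is}(X)$ with $a_{is},b_{is}\in\px$. The assumption says that
\begin{equation}\label{e:cyc}
\sum_sb_{is}h^\kappa a_{is}=0\qquad\text{for all }i
\end{equation}
on general large matrices. So \eqref{e:cyc} holds in the free skew field \cite{KVV}. By its universal property \cite[Chapter 7]{Coh}, it holds at every tuple in a skew field at which $h$ is nonzero.

Let $\mathbb{F}$ be the field of rational functions over $\C$ in commuting variables $u_{i,\alpha}$ and $\omega_\alpha$, where $\alpha\in\mathbb{Z}_{\ge0}^2$. Let $\partial_1,\partial_2$ be the commuting derivations of $\mathbb{F}$ that raise the two components of $\alpha$. With the product
$$a\star b=\sum_{j\ge0}\frac{\hbar^j}{j!}(\partial_1^ja)(\partial_2^jb),$$
the Laurent series $\mathbb{F}((\hbar))$ form a skew field. Integration by parts shows that all coefficients of a commutator lie in $\partial_1\mathbb{F}+\partial_2\mathbb{F}$.

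Evaluate $h$ at $u=(u_{1,0},\dots,u_{g,0})$. The result is nonzero, because $u$ specializes to an arbitrary tuple in the Weyl algebra, which satisfies no polynomial identity. The lowest coefficient $\tau$ of $h(u)$ is a nonconstant polynomial in the $u_{i,\alpha}$. Fix $i$ such that some $\tau_\alpha=\partial\tau/\partial u_{i,\alpha}$ is nonzero.

By \eqref{e:cyc}, the element $h(u)^\kappa\star\sum_sa_{is}(u)\star\omega_0\star b_{is}(u)$ is a sum of commutators. Its lowest coefficient is $\tau^\kappa\sum_\alpha\tau_\alpha\omega_\alpha$. The Euler operator $\sum_\alpha(-\partial)^\alpha\,\partial/\partial\omega_\alpha$ annihilates $\partial_1\mathbb{F}+\partial_2\mathbb{F}$, so
$$\sum_\alpha(-\partial)^\alpha(\tau^\kappa\tau_\alpha)=0.$$
Let $\beta$ be the largest index with $\tau_\beta\ne0$ in the graded lexicographic order. The displayed equation forces $\beta\ne0$. The variable $u_{i,2\beta}$ can occur only in the term $\alpha=\beta$, and its coefficient there is $\pm\partial(\tau^\kappa\tau_\beta)/\partial u_{i,\beta}$. So $\tau^\kappa\tau_\beta$ does not depend on $u_{i,\beta}$. If $j\ge1$ is the degree of $\tau$ in this variable, then $\kappa j+j-1=0$. Hence $j=1$ and $\kappa=0$.
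\end{proof}

\begin{prop}\label{p:null}
\mbox{}
\begin{enumerate}
\item The null functions for a nonconstant $f\in\px$ are the constants if $f-f(0)$ is a sum of commutators. Otherwise only $0$ is null.
\item The null functions for $w\in[F,F]\setminus\{1\}$ are the scalar multiples of $1/z$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\psi\neq0$ be null, with leading term $cz^\kappa$ at $\infty$. Substituting $sX$ for $X$ and letting $s\to\infty$ shows that $z^\kappa$ is null for the highest homogeneous part of $f$. So $\kappa=0$ by Lemma \ref{l:null}. For general $X$ it follows that
$$c\tr\big(f'(sX)E\big)=-\tr\big((\psi-c)(f(sX))\cdot f'(sX)E\big)=O(1/s).$$
The left-hand side is a polynomial in $s$, so it vanishes. Thus $1$ is null. Then $\psi-c$ is null and vanishes at $\infty$, so $\psi=c$ by the first step. Finally, $1$ is null exactly when $\tr f$ is constant on every $\mat{n}^g$. This happens exactly when $f-f(0)$ is a sum of commutators \cite[Corollary 4.7]{BK}.

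(2) By Magnus's embedding theorem, $w(I+sY)=I+s^jh(Y)+O(s^{j+1})$ for some nonzero homogeneous $h\in\px$ of degree $j\ge1$. If a null function has order $\kappa$ at $z=1$, then $z^\kappa$ is null for $h$. So no nonzero null function has a zero or a pole at $1$, and the space of null functions has dimension at most one. It contains $1/z$ because $\det w(X)=1$.
\end{proof}

\begin{lem}\label{l:apply}
Let $L$ satisfy {\rm(A1)} with $\infty\in\Sigma$. Assume that for general $X=(X_1,\dots,X_g)$ of large size, $\det L(I,X)$ is a nonzero scalar multiple of $\det(z-\varphi(X))$. If null functions for $\varphi$ have no poles outside $\Sigma$, then $L$ is admissible. Moreover, let $\psi\,dz$ be a rational differential with polar divisor at most $m\Sigma$. If it annihilates the Lie algebra of $G$ under the residue pairing, then $\psi$ is null.
\end{lem}

\begin{proof}
Let $p\notin\Sigma$. If $L_p\cong L_q$ with $q\ne p$, then $\det L_p(X)/\det L_q(X)$ depends only on the size of $X$. Taking the logarithmic derivative in $X$ shows that $(z-p)^{-1}-(z-q)^{-1}$ is null, where the second term is omitted if $q=\infty$. If $L/\fm_p^2L$ splits, then $\frac{d}{dz}\log\det L(X)$ at $p$ depends only on the size of $X$, so $(z-p)^{-2}$ is null. Both functions have a pole at $p$. Hence (A2) and (A3) hold.

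By \eqref{e:det}, the Lie algebra of $G$ contains the logarithmic derivatives of $\det L(I,X)$ with respect to $X$ at regular points. Up to an additive constant these are the functions $-\tr((z-\varphi(X))^{-1}\varphi'(X)E)$. By the residue theorem, pairing such a function with $\psi\,dz$ at $\Sigma$ gives $\tr(\psi(\varphi(X))\varphi'(X)E)$.
\end{proof}

The differentials in Lemma \ref{l:apply} give all linear functionals on $\cO_m$ that vanish on constants. Since $G$ is connected and contains $\C^*$, the lemma bounds $G$ from below.

\subsection{Polynomials}\label{ss62}

Let $f$ be as in Theorem \ref{ta:poly}. We may assume $f(0)=0$. Take a minimal Fornasini--Marchesini realization
$$f=c^\ti\Big(I-\sum_{i\ge1}N_ix_i\Big)^{-1}\sum_{i\ge1}b_ix_i$$
of size $d$, with $c$ the first standard basis vector. It is controllable and observable, and the $N_i$ are jointly nilpotent; see \cite{BGM} and \cite[Section 5]{HKV}. Put $\Delta_z=\diag(z,1,\dots,1)$ and
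$$L_z=\Big(Ix_0-\sum_iN_ix_i\Big)\Delta_z-\sum_ib_ic^\ti x_i.$$
Homogenizing the first column in $z$ gives a family with $\cF=\sO(-1)\oplus\sO^{d-1}$, $\cG=\sO^d$ and $L_\infty=Ix_0-\sum_iN_ix_i$. For $x_0=1$ we have
\begin{equation}\label{e:lin}
L_z=\Big(I-\sum_iN_ix_i\Big)\begin{pmatrix}z-f&0\\\star&I\end{pmatrix},
\end{equation}
and the first factor is invertible over $\px$. In particular, all fibers of $L$ are semistable. Let $\Sigma=\Lambda(f)\cup\{\infty\}$.

\begin{lem}\label{l:stab}
$L_\lambda$ is stable for $\lambda\notin\Sigma$.
\end{lem}

\begin{proof}
By \eqref{e:lin}, the matrix $L_\lambda|_{x_0=1}$ is stably associated to the irreducible polynomial $\lambda-f$. So it is not a product of two non-invertible matrices over $\px$; see \cite[Section 4]{HKV}. A composition series puts $L_\lambda$ in block triangular form, and thereby factors it. Hence all composition factors but one are invertible over $\px$ at $x_0=1$. By fact (3) of Subsection \ref{ss21}, these are isomorphic to the pencil $x_0$ of size one. If $L_\lambda$ is not stable, then $x_0$ is therefore a subpencil or a quotient of $L_\lambda$.

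In the first case there is $y\ne0$ with $N_i\Delta_\lambda y+(c^\ti y)b_i=0$ for all $i$. If $c^\ti y=0$, then $N_iy=0$ for all $i$, which contradicts observability. Otherwise all $b_i$ lie in $\sum_i\ran N_i\neq\C^d$, which contradicts controllability.

In the second case there is $y\neq0$ with $y^\ti N_i\Delta_\lambda+(y^\ti b_i)c^\ti=0$ for all $i$. Then every $y^\ti N_i$ is a multiple of $c^\ti$. If all of them vanish, then so do the $y^\ti b_i$, which contradicts controllability. Otherwise $c^\ti$ annihilates $\bigcap_i\ker N_i\ne0$, which contradicts observability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ta:poly}]
The curve $L$ is admissible by Lemmas \ref{l:stab} and \ref{l:apply} and Proposition \ref{p:null}. Let $\cT$ be the cokernel of $z-T$, with characteristic form $P=\det(z-T)$.

If $f$ is not a sum of commutators, then Lemma \ref{l:apply} gives $G=\cO_m^\times$. Otherwise $G$ contains the connected subgroup of units whose expansion in $1/z$ at $\infty$ has no linear term. For a regular tuple $(I,X)$ of size $n$, condition (iii) implies that $P/\det(z-f(X))$ lies in this subgroup. In both cases $P$ lies in $G$ modulo $\pi^m$.

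By (i) and (ii), Theorem \ref{t:main} applies with $k$ the largest dimension of an eigenspace of $T$. It gives $X$ with $\coker L(X)\cong\cT$. Since $L_\infty(X)$ is invertible, so is $X_0$, and we may replace each $X_i$ by $X_0^{-1}X_i$. By \eqref{e:lin}, the matrices $z-f(X)$ and $z-T$ then have isomorphic cokernels over $\C[z]$. So $f(X)$ is similar to $T$, and a conjugate of $X$ solves $f(X)=T$.
\end{proof}

\begin{rem}\label{r:comp}
Every nonconstant polynomial has the form $f=p(h)$ with $h$ not composite. If no eigenvalue of $T$ is a critical value of $p$, then $T=p(T')$ for a matrix $T'$ with the same eigenspaces. Suppose $h-h(0)$ is not a sum of commutators. Then Theorem \ref{ta:poly}, applied to $h$, shows that $f$ attains every $T$ that satisfies (i) and whose spectrum avoids a fixed finite set.
\end{rem}

\begin{rem}
If $f$ is a nonzero Lie polynomial, then $f-\lambda$ has degree one in the Poincar\'e--Birkhoff--Witt filtration of $\px$. This degree is additive and vanishes only on scalars. So $f$ is not composite and $\Lambda(f)=\emptyset$. If $f$ has no linear term, its values do not change when scalar matrices are added to the arguments. Hence $f(\mathfrak{sl}_n(\C)^g)$ contains every traceless matrix satisfying (i).
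\end{rem}

\subsection{Words}\label{ss63}

Let $w\in[F,F]\setminus\{1\}$ not be a proper power. View $F$ as the fundamental group of the graph with two vertices and $g+1$ edges $x_0,\dots,x_g$ joining them, by sending $x_i$ to $x_0^{-1}x_i$. Up to conjugation, $w$ becomes a cyclically reduced path
$$x_{a_1}^{-1}x_{b_1}\cdots x_{a_d}^{-1}x_{b_d},\qquad a_j\ne b_j\ne a_{j+1},$$
with indices modulo $d$. Here $d\ge2$. Define
$$L_z=\begin{pmatrix}zx_{a_1}&-x_{b_1}&&\\&x_{a_2}&\ddots&\\&&\ddots&-x_{b_{d-1}}\\-x_{b_d}&&&x_{a_d}\end{pmatrix},$$
and homogenize the first column as before. Let $\Sigma=\{0,\infty\}$. All fibers are semistable, and $X$ is regular exactly when the $X_i$ that occur in $L$ are invertible. If all $X_i$ are invertible, elimination shows that $L(X)$ and $z-w(X_0^{-1}X_1,\dots,X_0^{-1}X_g)$ have isomorphic cokernels, and that their determinants are proportional.

\begin{lem}\label{l:stabw}
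$L_\lambda$ is stable for $\lambda\ne0,\infty$.
\end{lem}

\begin{proof}
The rows and columns of $L_\lambda$ are the vertices of a cycle of length $2d$, whose edges are the nonzero entries. This cycle is immersed in the two-vertex graph, and the immersion is primitive because $w$ is not a proper power. Louder and Wilton \cite{LW} showed that every primitive immersion of a circle into a graph has a stacking, that is, a lift to an embedding into the product of the graph with $\mathbb{R}$. So the rows and the columns can be totally ordered in such a way that, for each $i$, the edges labeled $x_i$ form an order-preserving partial injection from columns to rows.

For a subspace $U$ let $\operatorname{in}U$ be the set of largest indices of its nonzero vectors, so that $|\operatorname{in}U|=\dim U$. Suppose $y$ has largest index $j$, and an edge labeled $x_i$ joins column $j$ to row $j'$. Then $A_iy$ has largest index $j'$. Hence $\operatorname{in}\sum_iA_iU$ contains all neighbors of $\operatorname{in}U$ in the cycle. A nonempty proper set of columns has more neighbors than elements.
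\end{proof}

\begin{proof}[Proof of Theorem \ref{ta:word}]
First let $w\in[F,F]$ not be a proper power. The curve $L$ is admissible by Lemmas \ref{l:stabw} and \ref{l:apply} and Proposition \ref{p:null}. Moreover, $G$ contains the connected subgroup of units with equal values at $0$ and $\infty$. For $T\in\SL_n(\C)$ and invertible $X_i$, the ratio $\det(z-T)/\det(z-w(X))$ lies in this subgroup. So Theorem \ref{t:main} applies to the cokernel of $z-T$. In the resulting tuple, replace by $I$ the matrices that do not occur in $L$. As in Subsection \ref{ss62}, we obtain $X\in\GL_n(\C)^g$ with $w(X)=T$. Rescaling the $X_i$ does not change $w(X)$, so we may take $X\in\SL_n(\C)^g$.

Every invertible matrix has roots of all orders with the same eigenspaces. This gives the statement about $\PGL_n(\C)$ for all powers of the words just treated, and hence for all of $[F,F]\setminus\{1\}$. If $w\notin[F,F]$, then setting all variables but one equal to $I$ reduces $w$ to a nontrivial power map, which is surjective.
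\end{proof}

\begin{proof}[Proof of Theorem \ref{ta:irr}]
For $f$ we have $\Sigma=\{\infty\}$, so $G/\C^*$ is unipotent. For $w$ the group $G$ is not all of $\cO_m^\times$, since otherwise Theorem \ref{t:main} would produce a value of $w$ with determinant different from $1$. So $G$ equals the group of units with equal values at $0$ and $\infty$, and again $G/\C^*$ is unipotent.

Let $\varphi$ stand for $f$ or $w$. Theorem \ref{t:irr}, after normalizing $X_0=I$, shows that the map $X\mapsto\det(z-\varphi(X))$ has irreducible general fiber. Let $T$ be a general value of $\varphi$. It has distinct eigenvalues by Theorems \ref{ta:poly} and \ref{ta:word}, so its centralizer $C\subseteq\GL_n(\C)$ is a torus. The fiber over $\det(z-T)$ is the associated bundle $\GL_n(\C)\times^C\varphi^{-1}(T)$. The connected group $C$ preserves each component of $\varphi^{-1}(T)$, so there is only one component.
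\end{proof}

\begin{thebibliography}{KBMRY20}

\bibitem[BGM05]{BGM} J. A. Ball, G. Groenewald, T. Malakorn, {\it Structured noncommutative multidimensional linear systems}, SIAM J. Control Optim. 44 (2005) 1474--1528.

\bibitem[BGKP12]{BGKP} T. Bandman, N. Gordeev, B. Kunyavski\u{\i}, E. Plotkin, {\it Equations in simple Lie algebras: variations on a theme of Borel}, J. Algebra 355 (2012) 67--79.

\bibitem[BZ16]{BZ} T. Bandman, Yu. G. Zarhin, {\it Surjectivity of certain word maps on $\operatorname{PSL}(2,\C)$ and $\SL(2,\C)$}, Eur. J. Math. 2 (2016) 614--643.

\bibitem[Bor83]{Bor} A. Borel, {\it On free subgroups of semisimple groups}, Enseign. Math. 29 (1983) 151--164.

\bibitem[BK09]{BK} M. Bre\v{s}ar, I. Klep, {\it Values of noncommutative polynomials, Lie skew-ideals and tracial Nullstellens\"atze}, Math. Res. Lett. 16 (2009) 605--626.

\bibitem[BV24]{BV} M. Bre\v{s}ar, J. Vol\v{c}i\v{c}, {\it Matrix evaluations of noncommutative rational functions and Waring problems}, arXiv:2401.11564.

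\bibitem[Coh06]{Coh} P. M. Cohn, {\it Free ideal rings and localization in general rings}, Cambridge University Press, 2006.

\bibitem[DM17]{DM} H. Derksen, V. Makam, {\it Polynomial degree bounds for matrix semi-invariants}, Adv. Math. 310 (2017) 44--63.

\bibitem[GKP18]{GKP} N. Gordeev, B. Kunyavski\u{\i}, E. Plotkin, {\it Geometry of word equations in simple algebraic groups over special fields}, Russian Math. Surveys 73 (2018) 753--796.

\bibitem[HKV18]{HKV} J. W. Helton, I. Klep, J. Vol\v{c}i\v{c}, {\it Geometry of free loci and factorization of noncommutative polynomials}, Adv. Math. 331 (2018) 589--626.

\bibitem[HKV22]{HKV2} J. W. Helton, I. Klep, J. Vol\v{c}i\v{c}, {\it Factorization of noncommutative polynomials and Nullstellens\"atze for the free algebra}, Int. Math. Res. Not. (2022) 343--372.

\bibitem[HLS15]{HLS} C. Y. Hui, M. Larsen, A. Shalev, {\it The Waring problem for Lie groups and Chevalley groups}, Israel J. Math. 210 (2015) 81--100.

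\bibitem[KVV12]{KVV} D. S. Kaliuzhnyi-Verbovetskyi, V. Vinnikov, {\it Noncommutative rational functions, their difference-differential calculus and realizations}, Multidimens. Syst. Signal Process. 23 (2012) 49--77.

\bibitem[KBMRY20]{KBMRY} A. Kanel-Belov, S. Malev, L. Rowen, R. Yavich, {\it Evaluations of noncommutative polynomials on algebras: methods and problems, and the L'vov--Kaplansky conjecture}, SIGMA 16 (2020) 071.

\bibitem[Kin94]{Kin} A. D. King, {\it Moduli of representations of finite-dimensional algebras}, Quart. J. Math. 45 (1994) 515--530.

\bibitem[KV17]{KV} I. Klep, J. Vol\v{c}i\v{c}, {\it Free loci of matrix pencils and domains of noncommutative rational functions}, Comment. Math. Helv. 92 (2017) 105--130.

\bibitem[LST19]{LST} M. Larsen, A. Shalev, P. H. Tiep, {\it The probabilistic Waring problem for finite simple groups}, Ann. of Math. 190 (2019) 561--608.

\bibitem[LW17]{LW} L. Louder, H. Wilton, {\it Stackings and the $W$-cycles conjecture}, Canad. Math. Bull. 60 (2017) 604--612.

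\bibitem[ML85]{ML} L. Makar-Limanov, {\it Algebraically closed skew fields}, J. Algebra 93 (1985) 117--135.

\bibitem[Olv93]{Olv} P. J. Olver, {\it Applications of Lie groups to differential equations}, 2nd ed., Springer, 1993.

\bibitem[Ros70]{Ros} H. H. Rosenbrock, {\it State-space and multivariable theory}, Wiley, 1970.

\bibitem[RSW95]{RSW} J. Rosenthal, J. M. Schumacher, J. C. Willems, {\it Generic eigenvalue assignment by memoryless real output feedback}, Systems Control Lett. 26 (1995) 253--260.

\bibitem[Row80]{Row} L. H. Rowen, {\it Polynomial identities in ring theory}, Academic Press, 1980.

\bibitem[ST21]{ST} J. Schneider, A. Thom, {\it Word images in symmetric and classical groups of Lie type are dense}, Pacific J. Math. 311 (2021) 475--504.

\bibitem[Vit26]{Vit} D. Vitas, {\it Asymptotic L'vov--Kaplansky conjecture}, arXiv:2612.07291.

\bibitem[Vol20]{Vol} J. Vol\v{c}i\v{c}, {\it Free Bertini's theorem and applications}, Proc. Amer. Math. Soc. 148 (2020) 3661--3671.

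\bibitem[Wan96]{Wan} X. A. Wang, {\it Grassmannian, central projection, and output feedback pole assignment of linear systems}, IEEE Trans. Automat. Control 41 (1996) 786--794.

\end{thebibliography}

\end{document}
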